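\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\n}{\nabla}

\begin{document}

\title[Finite time cavitation]{Finite time cavitation in the compressible Navier--Stokes system with density-dependent viscosity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a viscous compressible fluid can form a vacuum in finite time. For the barotropic Navier--Stokes system in dimension $n\geq 3$, and for an open range of power-law viscosities, we construct smooth radial data with positive density whose solutions keep the density bounded and drive it to zero at one point. There is no external force, and the singularity is stable under radial perturbations.

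For strong solutions with density in $W^{1,p}$, $p>n$, cavitation occurs in every dimension, in particular for the viscous Saint-Venant system. On the line with viscosity $\rho^\alpha$, this shows that the $H^1$ global existence theorem of Mellet and Vasseur does not extend to any $\alpha>\frac12$. The proof carries a one-dimensional conservation law along rays, analogous to the entropy law in the treatment of unidirectional flocks by Lear and Shvydkoy.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

We study the barotropic Navier--Stokes system
\begin{equation}\label{e:NS}
(x,t)\in\R^n\times\R^+\qquad
\left\{
\begin{aligned}
\p_t\rho+\n\cdot(\rho\bu)&=0,\\
\rho(\p_t\bu+\bu\cdot\n\bu)+\n(A\rho^\gamma)&=\n\cdot(2\mu\,\mathbb D\bu)+\n(\lambda\,\n\cdot\bu),
\end{aligned}\right.
\end{equation}
with initial data $(\rho_0,\bu_0)$ that tend to a constant state $(\bar\rho,0)$, $\bar\rho>0$, at infinity. Here $\mathbb D\bu$ is the symmetric gradient, $A>0$, $\gamma\geq1$, and
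\begin{equation}\label{e:visc}
\mu=a\rho^\alpha,\qquad\lambda=b\rho^\alpha,\qquad\alpha>0,\quad a>0,\quad 2a+nb>0 .
\end{equation}
The last two conditions say that the shear and bulk viscosities are positive.

The momentum equation is uniformly parabolic as long as the density stays away from $0$ and $\infty$. It is a long-standing question whether a solution with $\inf\rho_0>0$ can reach a vacuum in finite time. The answers known to us are all negative. In one dimension with constant viscosity they go back to Kanel' \cite{Ka}, see also Hoff and Smoller \cite{HS}. Mellet and Vasseur \cite{MV} excluded vacuum for all $H^1$ data when $\alpha<\frac12$. Larger exponents were reached under additional hypotheses on the data by Haspot \cite{Ha}, by Constantin, Drivas, Nguyen and Pasqualotto \cite{CDNP}, and by Kang and Vasseur \cite{KV}. Burtea and Haspot \cite{BH} covered all $\alpha>\frac12$, $\gamma\geq\max\{1,\alpha\}$, under a one-sided Lipschitz condition which smooth data satisfy.

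In higher dimensions, global regularity for large radial data was recently proved for certain viscosities obeying the Bresch--Desjardins relation $b=2(\alpha-1)a$, see \cite{CZZ,HMZ}. The singularities known to emerge from smooth positive densities are implosions, in which the density becomes infinite, see Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} and \cite{BCG}.

In this paper we show that vacuum does form. Our solutions are radial,
\begin{equation}\label{e:radial}
\rho=\rho(r,t),\qquad\bu=u(r,t)\,\frac xr,\qquad r=|x|,
\end{equation}
and their behavior is governed by the number
\begin{equation}\label{e:D}
D:=\alpha\,\frac{2a+nb}{2a+b}.
\end{equation}
We say that a solution on $[0,T)$, $T<\infty$, \emph{cavitates with exponent} $\nu>0$ if $\rho(0,t)\downarrow0$ as $t\uparrow T$ and
\begin{equation}\label{e:cav}
\rho(x,t)\approx\rho(0,t)+\min\{1,|x|\}^{\nu}\qquad\text{uniformly on }\R^n\times[0,T).
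\end{equation}
Thus the density remains bounded, and in the limit it vanishes at exactly one point. The main result reads as follows.

\begin{theorem}\label{t:smooth}
Let $n\geq3$ and suppose that
\begin{equation}\label{e:range}
2<D<2+\frac{2n(1-\alpha)}{n-2}.
\end{equation}
For any $A,\bar\rho>0$ and $\gamma\geq1$ there are radial data with $\rho_0>0$ and $(\rho_0-\bar\rho,\bu_0)\in C_c^\infty(\R^n)$ which have the following properties.
\begin{itemize}
\item {\em [Cavitation].} The solution of \eqref{e:NS} is smooth up to a finite time $T$, at which it cavitates with exponent $\frac{2n}{D-2}$. Moreover, $\rho(0,t)\lesssim(T-t)^{\frac2{D-2}}$.
\item {\em [Stability].} The same holds after any radial $H^\infty$ perturbation of the data that is sufficiently small in $W^{2,\infty}\times W^{1,\infty}$.
\end{itemize}
\end{theorem}

In three dimensions \eqref{e:range} becomes $2<D<8-6\alpha$. For each $\frac23<\alpha<1$ this is a non-empty open interval of ratios $b/a$, and for $\alpha\leq\frac89$ it contains all large ratios. One example is $\mu=\rho^{4/5}$, $\lambda=8\rho^{4/5}$. To our knowledge, these are the first unforced solutions of \eqref{e:NS} shown to develop a vacuum from smooth data without one.

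Near the origin our solutions expand around a minimum of the density. For this scenario the threshold $D=2$ and the restriction $n\geq3$ are sharp.

\begin{theorem}\label{t:sub}
Let $n\geq1$ and $D\leq\max\{2,\,2+n(\alpha-1)\}$. Consider a radial solution with $(\rho-\bar\rho,\bu)\in C^\infty([0,T);H^\infty)$, $\rho>0$ and $T<\infty$. If $u\geq0$ and $\p_r\rho\geq0$ in a centered ball transported by the flow, then $\rho$ is bounded away from zero in that ball, uniformly on $[0,T)$.
\end{theorem}

The hypothesis on $D$ always holds when $n\leq2$, and also under the Bresch--Desjardins relation. The upper bound in \eqref{e:range} comes from our method, and we do not claim that it is optimal. In particular, we leave the case of smooth data with $\alpha\geq1$ open.

The restrictions on dimension and viscosity disappear in the standard class of strong solutions, which we recall in Section~\ref{s:lwp}.

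\begin{theorem}\label{t:strong}
Let $n\geq1$, let the viscosities satisfy \eqref{e:visc}, and let $\gamma\geq\max\{1,\alpha\}$, $A,\bar\rho>0$. There exist $p>n$ and radial data with $\rho_0>0$, $\rho_0-\bar\rho\in W^{1,p}$ compactly supported, and $\bu_0\in C_c^\infty$, whose unique strong solution cavitates in finite time. Moreover,
\begin{itemize}
\item {\em [One dimension].} If $n=1$, any $p\in(1,\infty)$ with $1-\frac1p<\alpha$ can be taken. So for every $\alpha>\frac12$ vacuum forms from $H^1$ data.
\item {\em [Saint-Venant viscosity].} If $\alpha=1$ and $b=0$, any $p\in(n,\infty)$ can be taken.
\end{itemize}
\end{theorem}

Hence the exponent $\frac12$ in \cite{MV} cannot be raised, and the additional hypotheses on the data in \cite{Ha,BH} cannot simply be dropped.

Our approach has a parallel in the theory of alignment. In one dimension the Euler alignment system conserves the entropy $e=\p_xu+\phi\ast\rho$, see \cite{CCTT}. Lear and Shvydkoy \cite{LS} observed that this law survives in any dimension if the velocity keeps a fixed direction. They also treated nearby flows, where the law acquires a residual, by a bootstrap on that residual. Viscosity is a local form of alignment, a point of view developed in \cite{CDS}. With $2a+b=1$, the counterpart of the entropy is
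\[
e=\n\cdot(\bu+\rho^{\alpha-2}\n\rho),
\]
the divergence of the classical effective velocity \cite{Ka,BD}. In a radial flow each particle keeps its own direction, and this is enough to retain a scalar law along each ray. After a suitable weighting, its residual consists of a pressure term and a quadratic term, and the latter vanishes for plane waves.

While the residual stays small, the law fixes the density gradient in the mass variable. If $D>2$, a smooth profile with this gradient can fill only a bounded volume, however small its central density is. We start close to the maximal volume and push the fluid outward. The main task is to show that the residual remains small all the way to the singular time.

Two earlier ideas are close in spirit. A finite critical stretch underlies Ball's static theory of cavitation in elasticity \cite{Ba}. Blow-up forced by data that no regular equilibrium can accommodate is familiar from the harmonic map flow \cite{CDY}.

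\medskip
\noindent{\em Organization.} Section~\ref{s:lwp} recalls the local theory and gives a continuation criterion. In Section~\ref{s:law} we derive the conservation law and prove Theorem~\ref{t:sub}. Section~\ref{s:stab} contains the estimate of the residual. In Section~\ref{s:cav} we construct the data and prove Theorems~\ref{t:smooth} and~\ref{t:strong}.

\section{Local existence and continuation criterion}\label{s:lwp}

Given $n<p<\infty$, fix $\ell<\infty$ with $\frac2\ell+\frac np<1$. A \emph{strong solution} on $[0,T)$ is a solution with $\rho>0$ and
\begin{equation}\label{e:class}
\rho-\bar\rho\in C([0,T);W^{1,p}),\qquad
\bu\in L^\ell_{\rm loc}([0,T);W^{2,p})\cap W^{1,\ell}_{\rm loc}([0,T);L^p).
\end{equation}
By embedding, on compact time intervals $\rho$, $1/\rho$, $\bu$ and $\n\bu$ are bounded and H\"older continuous, and $\bu\to0$ uniformly as $|x|\to\infty$. We use the following standard result.

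\begin{theorem}[Local existence]\label{t:lwp}
Let $\rho_0>0$, $\rho_0-\bar\rho\in W^{1,p}$ and $\bu_0\in B^{2-2/\ell}_{p,\ell}$. Then \eqref{e:NS} has a unique maximal strong solution, whose lifespan is bounded below in terms of these norms and $\inf\rho_0$. If the data lie in $H^\infty$, the solution is smooth for a positive time, and stays so as long as $|1/\rho|_\infty$ and an $H^j$ norm with $j>\frac n2+2$ remain bounded.
\end{theorem}

For smooth data see \cite{VH}. The $L^p$ theory is due to Solonnikov \cite{So} and Danchin \cite{Da}, who work in bounded domains. On $\R^n$ the usual argument applies. In Lagrangian coordinates with flow map $\mathcal X$ one has $\rho=\rho_0/\det\n\mathcal X$, and the velocity solves a Lam\'e system with coefficients frozen at $t=0$. Apart from the pressure, each source term contains a factor controlled by $\n\mathcal X-I$, whose norm in the algebra $W^{1,p}$ is $O(t^{1-1/\ell})$. Maximal regularity then gives a contraction.

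By uniqueness, radial data produce solutions of the form \eqref{e:radial}. For $n=1$ this means that $\rho$ is even and $\bu$ is odd.

\begin{lemma}\label{l:cont}
Consider a radial strong solution on $[0,T)$, $T<\infty$.
\begin{itemize}
\item[(i)] If $\rho$, $1/\rho$, $\bu$ are bounded and $\n\rho$ is bounded in $L^p+L^\infty$ on $[0,T)$, then the solution extends beyond $T$.
\item[(ii)] If the data lie in $H^\infty$ and $\n\rho$ is bounded on compact time intervals, then the solution is smooth on $[0,T)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) A radial field satisfies $\n(\n\cdot\bu)=\Delta\bu$. So
\[
\p_t\bu-(2a+b)\rho^{\alpha-1}\Delta\bu=\mathbf f,\qquad|\mathbf f|\leq C(1+|\n\rho|)|\n\bu|+C|\n\rho|.
\]
The coefficient is uniformly H\"older in $x$, and also in $t$ because $\rho\bu$ is bounded. Since $p>n$, interpolation gives for any $\eta>0$
\[
\|\mathbf f\|_p\leq\eta\|\bu\|_{W^{2,p}}+C_\eta\|\bu\|_p+C\|\n\rho\|_p .
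\]
The continuity equation and our hypotheses give $\frac{d}{dt}\|\rho-\bar\rho\|_{W^{1,p}}\leq C\|\bu\|_{W^{2,p}}$. Put $Y(t)=\int_0^t(\|\bu\|^\ell_{W^{2,p}}+\|\p_t\bu\|_p^\ell)$. Then $\|\bu\|_p^\ell+\|\rho-\bar\rho\|^\ell_{W^{1,p}}\leq C(1+Y)$, and maximal regularity with $\eta$ small yields $Y(t)\leq C+C\int_0^tY$. Hence $Y$ is bounded, and by the trace theorem so are the norms in Theorem~\ref{t:lwp}.

(ii) Let $E_j=\|(\rho-\bar\rho,\bu)\|_{H^j}^2$. After absorbing $\|\n\bu\|_{H^j}$ into the dissipation, the classical commutator and product estimates give
\[
E_j'\leq C\big(|\rho|_\infty,|1/\rho|_\infty\big)\,\big(1+|\n\bu|_\infty^2+|\n\rho|_\infty^2\big)E_j .
\]
The factor on the right is bounded on compact subintervals of $[0,T)$.
\end{proof}

If $(\rho,\bu)$ is a solution, then $(l_0\rho,\frac{l_2}{l_1}\bu)(l_1x,l_2t)$ solves \eqref{e:NS} with $a,b$ multiplied by $l_0^{1-\alpha}l_2l_1^{-2}$ and $A$ multiplied by $l_0^{1-\gamma}l_2^2l_1^{-2}$. So the three numbers $\bar\rho$, $2a+b$, $A$ can be given arbitrary positive values without changing $D$. From now on
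\[
2a+b=1,
\]
and it suffices to prove Theorems~\ref{t:smooth} and~\ref{t:strong} for one value of $A$ and one value of $\bar\rho$.

\section{The conservation law along rays}\label{s:law}

Consider a radial strong solution whose data are smooth away from the origin. Set
\[
k=2(n-1)a\alpha\geq0,\qquad c=n-1-k,\qquad\text{so that}\quad D=n\alpha-k .
\]
We label particles by the mass variable $y\geq0$, defined by
\[
y^n=n\int_0^r\rho(r',t)\,r'^{\,n-1}\,dr',
\]
and regard all quantities as functions of $(y,t)$. A dot denotes $\p_t$ at fixed $y$, which is the material derivative, and the subscript $0$ marks initial values. Define
\[
s=\frac ry,\qquad h=\frac ur=\frac{\dot s}{s},\qquad q=\frac{\rho^\alpha}{\alpha},\qquad P=A\gamma\rho^{\gamma-\alpha}.
\]
Then $\p_r=\rho s^{n-1}\p_y$, and $s^{-n}$ is the mean of $\rho$ over the ball of radius $r$. The functions $s$ and $h$ are continuous up to $y=0$, with $\rho(0,t)=s(0,t)^{-n}$. Finally, let
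\[
U=s^{-c}u,\qquad Q=s^kq_y=s^{-c}\rho^{\alpha-2}\rho_r .
\]
Thus $U+Q$ is the effective velocity with the weight $s^{-c}$.

\begin{lemma}\label{l:law}
For $y>0$ we have
\begin{equation}\label{e:law}
\dot U+\dot Q=-c\,hU-PQ .
\end{equation}
\end{lemma}

\begin{proof}
For radial fields the momentum equation reads
\begin{equation}\label{e:mom}
\rho\dot u+Pq_r=(\rho^\alpha\,\n\cdot\bu)_r-k\,h\,q_r .
\end{equation}
The continuity equation gives $\rho^\alpha\n\cdot\bu=-\dot q$. Therefore
\[
\dot u=-s^{n-1}(\dot q_y+khq_y+Pq_y)=-s^{c}(\dot Q+PQ).
\]
It remains to use $\dot U=s^{-c}\dot u-chU$.
\end{proof}

In the class \eqref{e:class} this computation holds almost everywhere. Now \eqref{e:law} is a linear ODE for $U+Q$ whose coefficients and source are locally H\"older in $(y,t)$. So $\rho_r$ is locally H\"older in $r>0$. By interior Schauder estimates for \eqref{e:mom}, $u$ is of class $C^{2,1}$ in $\{r>0,\ t>0\}$, and the pointwise computations below are justified.

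Next we pass to the variable $\xi=\log r$ and introduce
\[
G=\frac{\rho_\xi}{\rho},\qquad X=\rho s^n-1 .
\]
Directly from the definitions,
\begin{equation}\label{e:X}
\p_\xi\log y=1+X,\qquad\p_\xi\log s=-X,\qquad X_\xi=(1+X)(G-nX),
\end{equation}
and $X\to0$ as $y\to0$. Since $\n\cdot\bu=nh+h_\xi$ and $\dot u=r(\dot h+h^2)$, equation \eqref{e:mom} becomes
\begin{equation}\label{e:h}
\cL h=-\frac{\rho^{\alpha-1}}{r^2}PG,\qquad
\cL f:=\dot f+hf-\frac{\rho^{\alpha-1}}{r^2}\Big[f_{\xi\xi}+(n+\alpha G)f_\xi+DGf\Big].
\end{equation}
We treat $\cL$ as a linear operator with coefficients given by the solution.

Let $0<\beta\leq2$ be a parameter. It will be the order of the density minimum, $\rho_0(x)-\rho_0(0)\approx|x|^\beta$, so smooth data correspond to $\beta=2$. Put
\[
g=y^{1-\beta}Q,\qquad Z=y^\beta s^D=r^\beta s^{D-\beta},\qquad\Theta=(1+X)^{1-\alpha}Z,
\]
\[
\omega=y^{2-\beta}s^{1-c},\qquad w=y^{1-\beta}U=\omega h .
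\]
Substituting $\rho=(1+X)s^{-n}$ we find
\begin{equation}\label{e:id}
G=g\,\Theta,\qquad\frac{\rho^{\alpha-1}}{r^2}=\frac1{\Theta\omega},\qquad\sigma:=\p_\xi\log Z=\beta-(D-\beta)X,
\end{equation}
while \eqref{e:law} turns into
\begin{equation}\label{e:gw}
\dot g+\dot w=-c\,hw-Pg .
\end{equation}
The function $\Gamma(X)=nX(1+X)^{\alpha-1}$ is a bijection of $[0,\infty)$ with $\Gamma'>0$, and the last equation in \eqref{e:X} reads
\begin{equation}\label{e:XG}
X_\xi=(1+X)^{2-\alpha}\big(gZ-\Gamma(X)\big).
\end{equation}
When $\beta<D$ we set
\[
X_*=\frac\beta{D-\beta},\qquad Z_*=\Gamma(X_*).
\]
The next lemma concerns a fixed time. Its second part is the volume bound described in the introduction.

\begin{lemma}\label{l:geom}
Suppose $0\leq g_-\leq g\leq g_+$ on $(0,y_1]$. Then the following hold on this interval.
\begin{itemize}
\item[(i)] $X\geq0$, $s$ is non-increasing in $y$, and
\begin{equation}\label{e:XZ}
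(1+X)^\alpha\leq\Big(\frac{s}{s(0)}\Big)^{n\alpha}+\frac{\alpha g_+}{\beta}Z\leq1+\frac{\alpha g_+}{\beta}Z .
\end{equation}
\item[(ii)] If $\beta<D$ and $g_->0$, then $Z\leq Z_*/g_-$ and $\Gamma(X)\leq Z_*g_+/g_-$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The density is non-decreasing, so it is at least its mean $s^{-n}$. Thus $X\geq0$, and $s$ is non-increasing by \eqref{e:X}. Integrating $q_y=gy^{\beta-1}s^{-k}$ gives $q(y)\leq q(0)+\beta^{-1}g_+y^\beta s(y)^{-k}$. Multiplying by $\alpha s^{n\alpha}$ we obtain \eqref{e:XZ}.

(ii) Define $s_*(y)$ by $y^\beta s_*^D=Z_*/g_-$, and let $r_*=ys_*$, $\rho_*=(1+X_*)s_*^{-n}$, $q_*=\rho_*^\alpha/\alpha$. These are powers of $y$, and one checks that
\[
r_*^{n-1}\p_yr_*=\frac{y^{n-1}}{\rho_*},\qquad\p_yq_*=g_-\,y^{\beta-1}s_*^{-k},\qquad r_*(0)=q_*(0)=0 .
\]
Since $s(0)$ is finite, $s<s_*$ for small $y$. On any interval $(0,y']$ on which $s\leq s_*$, we have $q_y\geq\p_yq_*$. Hence $\rho>\rho_*$ and $\p_yr^n<\p_yr_*^n$ there, so $s(y')<s_*(y')$. Therefore $s$ never reaches $s_*$, which is the bound on $Z$. By \eqref{e:XG}, $X$ decreases wherever $\Gamma(X)>Z_*g_+/g_-$. As $X$ starts from $0$, the second bound follows.
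\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sub}]
Let the ball be $\{y\leq y_1\}$ and take $\beta=2$. In the ball $g\geq0$, $w=s^{-c}\dot s\geq0$, $s\geq s_0$, and $\rho\geq s(0,t)^{-n}$. We need an upper bound on $s(0,t)$. The hypothesis on $D$ says that $c\leq1$ or $D\leq2$.

If $c<0$, then \eqref{e:gw} gives $\p_t[s^c(g+w)]=s^c(ch-P)g\leq0$, and so $\dot s\leq s^c(g+w)\leq C$. If $c\geq0$, then $g+w$ is non-increasing in time, and so $g\leq C$ and $\dot s\leq Cs^c$. This settles the case $c\leq1$.

Finally, let $c>1$ and $D\leq2$. The energy inequality bounds $\int u^2y^{n-1}\,dy$. Hence it bounds $\int_{y_1}^{2y_1}r\,dy$, and with it $r(y_1,t)$, on $[0,T)$. In the ball $Z=r^2s^{D-2}\leq Cr^2$, so $X\leq Cr^2$ by \eqref{e:XZ}. Therefore
\[
\log s(0,t)=\log s(y_1,t)+\int_0^{r(y_1,t)}X\,\frac{dr}r\leq C. \qedhere
\]
\end{proof}

\section{Stability of the expanding core}\label{s:stab}

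We now show that the relation $g\approx1$ persists near the origin for a time which does not depend on the central density. From here on $\gamma\geq\alpha$.

\begin{definition}\label{d:adm}
Let $0<\beta\leq2$, $\beta<D$ and $1\leq\theta\leq n$. Put
\[
G_*=Z_*\max\{1,(1+X_*)^{1-\alpha}\},\qquad\kappa=\frac{\theta(D-\beta)}\beta,\qquad\delta=c-1+\frac{(2-\beta)D}\beta-\kappa .
\]
The pair $(\beta,\theta)$ is \emph{admissible} if $\delta>0$ and
\begin{equation}\label{e:adm}
\theta(n-\theta)>G_*(D-\alpha\theta)\qquad\text{or}\qquad n=1 .
\end{equation}
\end{definition}

Condition \eqref{e:adm} will make $r^{-\theta}$ a supersolution of $\cL$, and $\delta>0$ will make the residual $hw$ integrable in time.

Fix an admissible pair and a smooth cutoff $0\leq\chi(y)\leq1$, equal to $1$ for $y\leq1$ and to $0$ for $y\geq2$. Let $J=\chi+(1-\chi)/r$. We call $\{0<y\leq1\}$ the \emph{core} and $\{y\geq1\}$ the \emph{exterior}. We take $A=\e^2$ and assume that the data satisfy
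\begin{equation}\label{e:data}
\begin{aligned}
&|g_0-1|\leq\e^2&&\text{in the core},\\
&C_0^{-1}\leq\rho_0,s_0\leq C_0,\quad|Q_0|\leq C_0&&\text{in the exterior},\\
&|h_0-\e\chi|\leq\tfrac14\e J_0&&\text{everywhere}.
\end{aligned}
\end{equation}
In this section all constants depend only on $n,\alpha,\gamma,D,\beta,\theta,\chi$ and $C_0$. They do not depend on $\e$ or on $\rho_0(0)$.

\begin{proposition}\label{p:stab}
There are $t_0\in(0,1]$ and $C_1$ such that the following holds for all sufficiently small $\e$. Let $T$ be the lifespan of a solution as in Section~\ref{s:law} with data satisfying \eqref{e:data}. Then for $t\leq t_0$, $t<T$,
\begin{align}
&\tfrac12\e\leq h\leq C_1\e s^\kappa,\qquad|g-1|\leq C_1\e s_0^{-\delta}+C_1\e^2\leq\tfrac12&&\text{in the core},\label{e:core}\\
&C_1^{-1}\leq\rho,s\leq C_1,\qquad|u|+|Q|\leq C_1&&\text{in the exterior}.\label{e:ext}
\end{align}
\end{proposition}

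\begin{proof}
Let $\eta\in(0,\frac12)$ be a small constant, fixed in Steps 1--4 independently of $\e$. We make the bootstrap assumption
\begin{equation}\label{e:boot}
|g-1|,\ |w|\leq\eta\quad\text{in the core},\qquad|u|,\ |Q-Q_0|\leq\eta\quad\text{in the exterior}.
\end{equation}
The suprema of these four quantities are continuous in $t<T$. For $w$ and $u$ this follows from \eqref{e:class} and $\beta\leq2$, and for $g$ and $Q$ it then follows from \eqref{e:gw} and \eqref{e:law}.

Whenever $|g-1|\leq\frac12$ in the core, Lemma~\ref{l:geom} gives $y^\beta\leq2Z_*s^{-D}$, and hence
\begin{equation}\label{e:omega}
\omega\leq Cs^{-\kappa-\delta}\qquad\text{in the core}.
\end{equation}
Initially $s_0\geq s_0(1)\geq C_0^{-1}$ in the core, so $|w_0|\leq C\e s_0^{-\delta}\leq C\e$. Also $|u_0|\leq C\e$ in the exterior. Thus \eqref{e:boot} holds strictly at $t=0$. We assume it on $[0,t^*]$, where $t^*<T$ and $t^*\leq t_0$, and improve it. The time $t_0$ is chosen in Step 4.

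\medskip
\noindent{\sc Step 1: coefficients.} In the exterior $|r-r_0|\leq\eta$. Hence $|s-s_0|\leq\eta$ and $|\p_y(q-q_0)|\leq C\eta$. For every integer $j\geq1$,
\[
n\Big|\int_j^{j+1}\Big(\frac1\rho-\frac1{\rho_0}\Big)y^{n-1}\,dy\Big|=\Big|\big[r^n-r_0^n\big]_{y=j}^{y=j+1}\Big|\leq C\eta\,j^{n-1}.
\]
So $|\rho^{-1}-\rho_0^{-1}|\leq C\eta$ at some point of $[j,j+1]$. For small $\eta$ it follows that $|q-q_0|\leq C\eta$ on the whole interval. Consequently,
\begin{equation}\label{e:extc}
\rho\approx1,\qquad s\approx1,\qquad|Q|\leq C,\qquad|G|\leq Cr,\qquad|h|\leq C\qquad\text{in the exterior}.
\end{equation}
In the core $\rho$ increases and $s$ decreases with $y$. So $\rho\leq C$, $s\geq C^{-1}$ and $P\leq C\e^2$ everywhere. From \eqref{e:X}, \eqref{e:h}, \eqref{e:extc} and $\theta\geq1$ we obtain
\begin{equation}\label{e:extL}
|\cL\chi|+\Big|\cL\frac{1-\chi}r\Big|+|\cL r^{-\theta}|\leq\frac Cr,\qquad|\cL h|\leq\frac{C\e^2}r\qquad\text{in the exterior}.
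\end{equation}
In the core, Lemma~\ref{l:geom} together with \eqref{e:X} and \eqref{e:id} gives
\begin{equation}\label{e:corec}
Z\leq\frac{Z_*}{1-\eta},\qquad0\leq X\leq X_*+C\eta,\qquad0<G\leq G_*+C\eta,\qquad X+G+\Theta+|X_\xi|\leq CZ .
\end{equation}

\medskip
\noindent{\sc Step 2: a comparison principle.} By \eqref{e:h} and \eqref{e:id},
\[
\Lambda:=\Theta\omega\,r^\theta\cL r^{-\theta}=\theta(n-\theta)-G(D-\alpha\theta)-(\theta-1)\Theta w .
\]
We claim that $\Lambda\geq0$ in the core. If $n=1$, then $\theta=1$ and $D=\alpha$, so $\Lambda=0$. Otherwise we use $\Theta|w|\leq2\eta G$ to get
\[
\Lambda\geq\theta(n-\theta)-G(D-\alpha\theta+2n\eta).
\]
The right side is affine in $G$ and non-negative at $G=0$. By \eqref{e:adm} it is positive at $G=G_*+C\eta$ when $\eta$ is small. This proves the claim.

Let $W=e^{Lt}\big(r^{-\theta}+(1-\chi)/r\big)$. The expression in parentheses is comparable to $1/r$ in the exterior. So for large $L$, the claim and \eqref{e:extL} give $\cL W>0$ for all $r>0$.

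Now let $f$ be continuous on $\{r>0\}\times[0,t^*]$, of class $C^{2,1}$ for $t>0$, and bounded above. Suppose that $\limsup_{r\to\infty}rf\leq0$ uniformly in $t$. Then
\begin{equation}\label{e:comp}
\cL f\leq0\quad\text{and}\quad f|_{t=0}\leq0\qquad\Longrightarrow\qquad f\leq0 .
\end{equation}
Indeed, $W\to\infty$ at the origin and $W\geq1/r$ near infinity. If $S=\sup f/W$ were positive, it would therefore be attained at a point with $r>0$ and $t>0$. There $f-SW$ has a zero maximum, so $\cL(f-SW)\geq0$. This contradicts $\cL f\leq0<\cL W$.

\medskip
\noindent{\sc Step 3: the upper barrier.} We flatten $r^{-\theta}$ near the origin, on a scale determined by the solution itself. Let $m=\theta/\beta$ and
\[
\psi(z)=z^m(1-z)_+^2,\qquad\Psi(z)=\int_0^z\psi(z')\,\frac{dz'}{z'} .
\]
Then $\Psi\in C^2(0,\infty)$ is constant for $z\geq1$, and $\Psi\geq\psi/m$ because $(1-z)_+^2$ is non-increasing. Put $z=BZ$ with $B$ large. Since $\dot z=Dhz$ and $z_\xi=\sigma z$, we find for $z<1$
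\[
\Theta\omega\,r^\theta\cL\big(r^{-\theta}\Psi(z)\big)=\Lambda\Psi+\psi\Big[D\Theta w-\sigma_\xi-(n-2\theta+\alpha G)\sigma-m\sigma^2+\frac{2\sigma^2z}{1-z}\Big].
\]
In the core, \eqref{e:corec} shows that $\sigma-\beta$, $\sigma_\xi$, $G$ and $\Theta w$ are all $O(Z)$, with constants independent of $B$. Moreover, since $\Lambda\geq0$,
\[
\Lambda\Psi\geq\frac{\Lambda\psi}m\geq\psi\big(\beta(n-\theta)-CZ\big).
\]
The terms of order zero cancel:
\[
\beta(n-\theta)-(n-2\theta)\beta-m\beta^2=0 .
\]
What remains is at least $\psi Z(2\sigma^2B-C)$. This is non-negative for large $B$, because $Z<1/B$ forces $\sigma\geq\beta/2$. Where $z\geq1$ only the term $\Lambda\Psi\geq0$ is present. Thus $\cL(r^{-\theta}\Psi(BZ))\geq0$ throughout the core.

By \eqref{e:extc} we may also arrange that $BZ\geq1$ in the exterior. Fix such a $B$ and set
\[
F=r^{-\theta}\Psi(BZ)+\frac{1-\chi}r .
\]
In the core $Z$ is bounded, so $F\approx r^{-\theta}Z^m=s^\kappa$. In the exterior $F\approx1/r$ and $|\cL F|\leq C/r$. Choose $K\geq1$ so that $h_0\leq K\e F_0$. Increase $L$ so that $\cL(e^{Lt}F)\geq1/r$ in the exterior. Then $\overline h=K\e e^{Lt}F$ satisfies $\cL\overline h\geq0\geq\cL h$ in the core, and $\cL\overline h\geq\e/r\geq\cL h$ in the exterior. Applying \eqref{e:comp} to $h-\overline h$, we conclude that
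\begin{equation}\label{e:up}
h\leq C\e s^\kappa\quad\text{in the core},\qquad u\leq C\e\quad\text{in the exterior}.
\end{equation}

\medskip
\noindent{\sc Step 4: the lower barrier.} For $M\geq1$ let
\[
\underline h=\e\Big(\chi-\big(\tfrac14+Mt\big)J\Big),\qquad t_0=\frac1{4M}.
\]
By \eqref{e:data}, $\underline h\leq h$ at $t=0$. In the exterior $J\approx1/r$, so \eqref{e:extL} allows us to fix $M$ such that for $t\leq t_0$
\[
\cL\underline h\leq\e\Big(\frac Cr-MJ\Big)\leq-\frac\e r\leq\cL h .
\]
In the core $\underline h=\e(\frac34-Mt)\geq\frac12\e$, and $Dg-w\geq D/2$ for small $\eta$. Hence
\[
\cL\underline h=-\e M-\frac{Dg-w}\omega\,\underline h\leq-\frac{D\e}{4\omega}\leq-\frac{Pg}\omega=\cL h,
\]
where we used $P\leq C\e^2$. Applying \eqref{e:comp} to $\underline h-h$ gives
\begin{equation}\label{e:low}
h\geq\tfrac12\e\quad\text{in the core},\qquad u\geq-C\e\quad\text{in the exterior}.
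\end{equation}

\medskip
\noindent{\sc Step 5: the residual.} In the core $s$ increases with time by \eqref{e:low}. From \eqref{e:omega} and \eqref{e:up},
\[
0<w=\omega h\leq C\e s^{-\delta}\leq C\e s_0^{-\delta}.
\]
Since $h=\dot s/s>0$, the residual is dominated by a total derivative:
\[
\int_0^thw\,dt'\leq C\e\int_0^ts^{-\delta-1}\dot s\,dt'\leq C\e s_0^{-\delta}.
\]
This bound holds however large $s$ becomes. Integrating \eqref{e:gw} we obtain
\[
|g-1|\leq C\e s_0^{-\delta}+C\e^2\leq C\e .
\]
In the exterior $|u|\leq C\e$, and then \eqref{e:law} gives $|Q-Q_0|\leq C\e$.

For small $\e$, all four quantities in \eqref{e:boot} are therefore at most $\eta/2$. By continuity, \eqref{e:boot} and its consequences hold for all $t\leq t_0$, $t<T$.
\end{proof}

\section{Formation of vacuum}\label{s:cav}

We first construct densities that nearly saturate the volume bound of Lemma~\ref{l:geom}.

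\begin{lemma}\label{l:data}
Let $0<\beta\leq2$ and $\beta<D$. For each $\rho_c>0$ there is a radial density with $\rho(0)=\rho_c$ and $g=\chi(y)$. It is a smooth non-decreasing function of $|x|^\beta$, and it is constant for large $|x|$. As $\rho_c\to0$,
\begin{equation}\label{e:sat}
Z(y)\to Z_*\qquad\text{for every }y\in(0,1],
\end{equation}
while $\rho^{\pm1}$, $s^{\pm1}$ and $Q$ remain uniformly bounded in the exterior.
\end{lemma}

\begin{proof}
The equation $g=1$ is equivalent to $\rho^{\alpha-2}\rho_r=r^{\beta-1}s^{c+1-\beta}$. With $\rho=R(r^\beta)$ it reads
\[
\beta R'(z)=R(z)^{2-\alpha}\Big(n\int_0^1R(z\tau^\beta)\,\tau^{n-1}\,d\tau\Big)^{\frac{\beta-1-c}n},\qquad R(0)=\rho_c .
\]
Picard iteration gives a unique solution for small $z\geq0$, and differentiating the equation shows that it is smooth up to $z=0$. We continue it by the regular system
\[
q_y=\chi\,y^{\beta-1+k}r^{-k},\qquad r_y=y^{n-1}r^{1-n}\rho^{-1}.
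\]
Both $q$ and $r$ are non-decreasing, so the right sides are locally bounded and the solution is global.

To prove \eqref{e:sat} we may replace $\chi$ by $1$. The system is then invariant under
\[
s(y)\mapsto l^{\beta/D}s(ly),\qquad\rho(y)\mapsto l^{-n\beta/D}\rho(ly),\qquad Z(y)\mapsto Z(ly).
\]
So it is enough to take $\rho_c=1$ and show that $Z\to Z_*$ as $y\to\infty$. By Lemma~\ref{l:geom}, $Z\leq Z_*$ and $0\leq X\leq X_*$. Hence $\xi\to\infty$ with $y$, and $\sigma\geq0$, so $Z$ increases to a limit $Z_\infty>0$. Equation \eqref{e:XG} then gives $X\to\Gamma^{-1}(Z_\infty)$. Thus $\sigma=\p_\xi\log Z$ has a limit, which must be zero. This means that $X\to X_*$ and $Z_\infty=Z_*$.

For small $\rho_c$ we now have $s(1)\approx1$ and $\rho(1)\approx1$. In the exterior $0\leq Q\leq2$ and $r\geq r(1)$, so $q_y$ is bounded, and it vanishes for $y\geq2$. Hence $\rho\approx1$ there. Finally, the mean density $s^{-n}$ lies between $s(1)^{-n}$ and $\sup\rho$.
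\end{proof}

We fix $C_0$ strictly larger than the exterior bounds of Lemma~\ref{l:data}, and take $t_0$ and $C_1$ from Proposition~\ref{p:stab}. We then choose $y_1\in(0,1)$ so small that
\begin{equation}\label{e:y1}
C_1\Big(\frac{2y_1^\beta}{Z_*}\Big)^{\delta/D}\leq\frac{Dt_0}4 .
\end{equation}

\begin{proposition}\label{p:cav}
Let $(\beta,\theta)$ be admissible, let $n<p<\infty$ satisfy $p(1-\beta)<n$, and let $A=\e^2$ with $\e$ sufficiently small. Consider a radial strong solution whose data are smooth away from the origin and satisfy \eqref{e:data} and
\begin{equation}\label{e:near}
Z_0(y_1)\geq(1-\e^2)Z_* .
\end{equation}
Then it cavitates at a time $T\leq t_0$ with exponent $\frac{n\beta}{D-\beta}$, and $\rho(0,t)\lesssim(T-t)^{n/\kappa}$.
\end{proposition}

\begin{proof}
Suppose that the lifespan $T$ exceeds $t_0$. Since $\dot Z=DhZ$, the lower bound in \eqref{e:core} gives
\[
Z(y_1,t_0)\geq(1-\e^2)\big(1+\tfrac12Dt_0\e\big)Z_* .
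\]
On the other hand, for $y\leq y_1$ we have $s_0(y)\geq s_0(y_1)\geq(Z_*/2y_1^\beta)^{1/D}$. By \eqref{e:core} and \eqref{e:y1},
\[
g(y,t_0)\geq1-\tfrac14Dt_0\e-C_1\e^2\qquad\text{on }(0,y_1].
\]
Lemma~\ref{l:geom}(ii) now implies
\[
(1-\e^2)\big(1+\tfrac12Dt_0\e\big)\big(1-\tfrac14Dt_0\e-C_1\e^2\big)\leq1 .
\]
The left side equals $1+\frac14Dt_0\e+O(\e^2)$, so this is false for small $\e$. Hence $T\leq t_0$, and \eqref{e:core}--\eqref{e:ext} hold on all of $[0,T)$.

The function $s(0,t)$ is increasing. Suppose it is bounded. Then $\rho$, $1/\rho$, $s$, $1/s$ and $u$ are bounded on $\R^n\times[0,T)$, and
\begin{equation}\label{e:grad}
|\n\rho|=\rho^{2-\alpha}s^c|Q|\leq C\big(1+r^{\beta-1}\mathbf 1_{r<1}\big).
\end{equation}
The right side lies in $L^p+L^\infty$, so Lemma~\ref{l:cont}(i) extends the solution past $T$, a contradiction. Therefore $s(0,t)\uparrow\infty$, that is, $\rho(0,t)\downarrow0$. Integrating $\dot s\leq Cs^{1+\kappa}$ at $y=0$ from $t$ to $T$ gives $s(0,t)^{-\kappa}\leq C(T-t)$, which is the stated rate.

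It remains to verify \eqref{e:cav}. In the exterior it follows from \eqref{e:ext}. In the core $r$ and $X$ are bounded, so $\rho\approx s^{-n}$. By Lemma~\ref{l:geom},
\[
s\leq s(0,t),\qquad r^\beta s^{D-\beta}\leq2Z_*,\qquad1\leq\Big(\frac s{s(0,t)}\Big)^{n\alpha}+Cr^\beta s^{D-\beta}.
\]
The first two inequalities bound $s^{-1}$ from below. In the third, one of the two terms is at least $\frac12$, which bounds $s^{-1}$ from above. Together they give
\[
s^{-1}\approx s(0,t)^{-1}+r^{\frac\beta{D-\beta}} . \qedhere
\]
\end{proof}

For any admissible pair, data of this kind exist. Fix a small $\e$, take $\rho_0$ from Lemma~\ref{l:data}, and set
\begin{equation}\label{e:u0}
\bu_0(x)=\e\chi(y)\,x .
\end{equation}
Then $\bu_0\in C_c^\infty$. If $\bar\rho$ denotes the value of $\rho_0$ near infinity, then $\rho_0-\bar\rho$ is compactly supported, and it belongs to $W^{1,p}$ whenever $p(1-\beta)<n$. For $\rho_c$ small enough, all inequalities in \eqref{e:data} and \eqref{e:near} hold with room to spare. In view of the scaling in Section~\ref{s:lwp}, it remains to exhibit admissible pairs.

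\begin{proof}[Proof of Theorem~\ref{t:smooth}]
Condition \eqref{e:range} forces $\alpha<1\leq\gamma$. Take $\beta=2$ and $\theta=n$. Then $\beta<D$, and \eqref{e:adm} holds because $D-n\alpha=-k<0$. Also
\[
\kappa=\frac n2(D-2),\qquad\delta=n-2-k-\kappa=n(1-\alpha)-\frac{n-2}2(D-2)>0 .
\]
So the pair is admissible, and Proposition~\ref{p:cav} gives cavitation with the stated exponent and rate. The initial density is a smooth function of $|x|^2$. On compact subintervals of $[0,T)$ the bound \eqref{e:grad} holds, so the solution is smooth by Lemma~\ref{l:cont}(ii).

For stability, regard $s_0$, $Q_0$, $h_0$, $u_0$ and
\[
g_0=s_0^{1-c}\rho_0^{\alpha-2}\,\frac{\p_r\rho_0}r
\]
as functions of $r$. They depend continuously, in the uniform norm, on radial data in $W^{2,\infty}\times W^{1,\infty}$ with density bounded below. The label $y=r/s_0$ then depends continuously on the data, locally uniformly. Hence \eqref{e:data} and \eqref{e:near} persist under small perturbations, and Proposition~\ref{p:cav} applies to the perturbed solution.
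\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:strong}]
Take $\theta=1$. Then
\[
\delta=c+\frac{(1-\beta)D}\beta,
\]
and for $n\geq2$ condition \eqref{e:adm} reads $n-1>G_*(D-\alpha)$. As $\beta\to0$ we have $\delta\to\infty$ and $G_*\to0$. So $(\beta,1)$ is admissible for all small $\beta$, and any $p$ with $n<p<n/(1-\beta)$ can be used.

If $n=1$, or if $\alpha=1$ and $b=0$, then $c=0$ and $D=\alpha$. In these cases $(\beta,1)$ is admissible for every $\beta<\min\{1,\alpha\}$. For $p$ as in the statement, we choose such a $\beta$ with $\beta>1-n/p$.
\end{proof}

\begin{remark}
For viscosities linear in the density, another choice of $\theta$ gives more regular data. If $\alpha=1$, then $c=D-1$ and $\delta=(2-\theta)(D-\beta)/\beta$. So when $n\geq2$ and $1<D<2$, the pair $(\beta,D)$ is admissible for every $\beta<D$, and cavitation occurs from $C^1$ densities. This covers all $b>0$ in two dimensions. In three dimensions with $\frac23a<b<2a$ one can take $\beta>\frac32$, which gives data in $H^3(\R^3)$.
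\end{remark}

\begin{thebibliography}{99}

\bibitem{Ba} J.~M. Ball. Discontinuous equilibrium solutions and cavitation in nonlinear elasticity. {\em Philos. Trans. Roy. Soc. London Ser. A}, 306:557--611, 1982.

\bibitem{BD} D. Bresch and B. Desjardins. Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model. {\em Comm. Math. Phys.}, 238:211--223, 2003.

\bibitem{BCG} T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano. Smooth imploding solutions for 3D compressible fluids. {\em Forum Math. Pi}, 13, 2025.

\bibitem{BH} C. Burtea and B. Haspot. New effective pressure and existence of global strong solution for compressible Navier--Stokes equations with general viscosity coefficient in one dimension. {\em Nonlinearity}, 33:2077--2105, 2020.

\bibitem{CCTT} J.~A. Carrillo, Y.-P. Choi, E. Tadmor and C. Tan. Critical thresholds in 1D Euler equations with non-local forces. {\em Math. Models Methods Appl. Sci.}, 26:185--206, 2016.

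\bibitem{CDY} K.-C. Chang, W.-Y. Ding and R. Ye. Finite-time blow-up of the heat flow of harmonic maps from surfaces. {\em J. Differential Geom.}, 36:507--515, 1992.

\bibitem{CZZ} G.-Q. Chen, J. Zhang and S. Zhu. Global regular solutions of the multidimensional degenerate compressible Navier--Stokes equations with large initial data of spherical symmetry. Preprint, 2025.

\bibitem{CDNP} P. Constantin, T.~D. Drivas, H.~Q. Nguyen and F. Pasqualotto. Compressible fluids and active potentials. {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 37:145--180, 2020.

\bibitem{CDS} P. Constantin, T.~D. Drivas and R. Shvydkoy. Entropy hierarchies for equations of compressible fluids and self-organized dynamics. {\em SIAM J. Math. Anal.}, 52:3073--3092, 2020.

\bibitem{Da} R. Danchin. On the solvability of the compressible Navier--Stokes system in bounded domains. {\em Nonlinearity}, 23:383--407, 2010.

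\bibitem{Ha} B. Haspot. Existence of global strong solution for the compressible Navier--Stokes equations with degenerate viscosity coefficients in 1D. {\em Math. Nachr.}, 291:2188--2203, 2018.

\bibitem{HS} D. Hoff and J. Smoller. Non-formation of vacuum states for compressible Navier--Stokes equations. {\em Comm. Math. Phys.}, 216:255--276, 2001.

\bibitem{HMZ} X. Huang, W. Meng and X. Zhang. On global classical and weak solutions with arbitrary large initial data to the multi-dimensional viscous Saint-Venant system and compressible Navier--Stokes equations subject to the BD entropy condition under spherical symmetry. Preprint, 2025.

\bibitem{Ka} Ya.~I. Kanel'. On a model system of equations of one-dimensional gas motion. {\em Differ. Uravn.}, 4:721--734, 1968.

\bibitem{KV} M.-J. Kang and A. Vasseur. Global smooth solutions for 1D barotropic Navier--Stokes equations with a large class of degenerate viscosities. {\em J. Nonlinear Sci.}, 30:1703--1721, 2020.

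\bibitem{LS} D. Lear and R. Shvydkoy. Existence and stability of unidirectional flocks in hydrodynamic Euler Alignment systems. arXiv:1911.10661, 2019.

\bibitem{MV} A. Mellet and A. Vasseur. Existence and uniqueness of global strong solutions for one-dimensional compressible Navier--Stokes equations. {\em SIAM J. Math. Anal.}, 39:1344--1365, 2008.

\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel. On the implosion of a compressible fluid II: singularity formation. {\em Ann. of Math. (2)}, 196:779--889, 2022.

\bibitem{So} V.~A. Solonnikov. Solvability of the initial-boundary-value problem for the equations of motion of a viscous compressible fluid. {\em J. Soviet Math.}, 14:1120--1133, 1980.

\bibitem{VH} A.~I. Vol'pert and S.~I. Hudjaev. On the Cauchy problem for composite systems of nonlinear differential equations. {\em Math. USSR-Sb.}, 16:517--544, 1972.

\end{thebibliography}

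\end{document}
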